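# Bases and bounded approximation in spaces of holomorphic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all open Riemann surfaces $R$ for which $\mathcal O(R)$ has a Schauder basis. For example, the space of holomorphic functions on the unit disc minus the points $1-1/j$ has no basis. We prove that $\mathcal O(D)$ nevertheless has the bounded approximation property for every plane domain $D$. In two variables even this property fails, for a bounded contractible Runge domain of holomorphy.

## 1. Introduction

For a connected Stein manifold $M$, let $\mathcal O(M)$ be the nuclear Fréchet space of all holomorphic functions, with the compact-open topology. Let $\Delta$ be the unit disc. We address two questions.

1. Does $\mathcal O(M)$ have a Schauder basis?
2. Does it at least have the *bounded approximation property* (BAP), that is, a sequence of continuous finite-rank operators $T_n$ with $T_nf\to f$ for every $f$?

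A separable Fréchet space has the BAP exactly when it is isomorphic to a complemented subspace of a Fréchet space with a basis (Pełczyński, Matyszczyk; see [B1]).

### Previous results

The existence of bases in $\mathcal O(M)$ and the isomorphic classification of these spaces are classical problems; see [MH, ZSS]. The main known results, for $\dim M=d$, are as follows.

* $\mathcal O(M)\cong\mathcal O(\Delta^d)$ if and only if $M$ is *hyperconvex*, that is, has a bounded plurisubharmonic exhaustion (Zakharyuta, Aytuna; see [A1]). Aytuna [A3] proved that this is also equivalent to tameness of $\mathcal O(M)$.
* $\mathcal O(M)\cong\mathcal O(\mathbb C^d)$ if and only if $M$ is *parabolic*, that is, every plurisubharmonic function bounded above is constant (Aytuna, Krone and Terzioğlu [AKT]; see [AS]).
* For a domain $D\subsetneq\widehat{\mathbb C}$, the space $\mathcal O(D)$ is isomorphic to $\mathcal O(\Delta)$, $\mathcal O(\mathbb C)$ or their product if and only if $\widehat{\mathbb C}\setminus D$ is the disjoint union of a polar compact set and a compact set regular for the Dirichlet problem. Either set may be empty (Zakharyuta [Z]).

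Nuclear Fréchet spaces without a basis were first constructed by Mityagin and Zobin [MZ], and without the BAP by Dubinsky [Du]. Vogt [V] gave an example without the BAP consisting of smooth functions. Bonet [B2] realized abstract counterexamples as spaces of certain holomorphic functions, with topologies finer than the compact-open one. Domański and Vogt [DV] proved that the non-metrizable space of real analytic functions has no basis. To my knowledge, no Stein manifold was known for which either question above has a negative answer.

### New results

A *core* of an open Riemann surface $R$ is a compact, connected, smoothly bounded subsurface $Q$ such that no component of $R\setminus Q$ is relatively compact. These components are the *ends* of $Q$. Cores exhaust $R$. We write $Q\Subset N$ if $Q\subset\operatorname{int}N$.

For cores $Q\Subset N$, let $h_{Q,N}$ be the continuous function that equals $1$ on $Q$, vanishes off $\operatorname{int}N$, and is harmonic in between. As $N\uparrow R$, these functions increase locally uniformly to a positive continuous function $h_Q\le1$. An end $V$ of $Q$ is *parabolic* if $h_Q\equiv1$ on $V$. It is *regular* if $h_Q(z)\to0$ as $z\in V$ leaves every compact subset of $R$.

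**Theorem A.** *For a connected open Riemann surface $R$, the following are equivalent.*

1. *$\mathcal O(R)$ has a Schauder basis.*
2. *$\mathcal O(R)$ is isomorphic to a complemented subspace of a nuclear Fréchet space with a basis.*
3. *$R$ has a core each of whose ends is parabolic or regular.*
4. *$\mathcal O(R)$ is isomorphic to $\mathcal O(\Delta)$, $\mathcal O(\mathbb C)$ or $\mathcal O(\Delta)\times\mathcal O(\mathbb C)$.*

Thus the domains in Zakharyuta's theorem are the only plane domains for which a basis exists. For example,
$$\mathcal O\big(\Delta\setminus\{1-1/j:j\ge1\}\big)\quad\text{has no Schauder basis,}$$
because the end adjacent to the unit circle is never parabolic or regular.

**Theorem B.** *For every domain $D\subset\mathbb C$, the space $\mathcal O(D)$ has the BAP. More precisely, given $z_0\in D$, there are $a_{nj}\in\mathcal O(D)$ such that*
$$f=\lim_{n\to\infty}\sum_{j=0}^{N_n}f^{(j)}(z_0)\,a_{nj}\qquad\text{for every }f\in\mathcal O(D).$$

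**Theorem C.** *For every $d\ge2$ there is a bounded, contractible, pseudoconvex Runge domain $\Omega\subset\mathbb C^d$ such that $\mathcal O(\Omega)$ fails the BAP.*

On this domain the polynomials are dense, but no sequence of continuous finite-rank operators approximates every holomorphic function. By Theorem B, the restriction $d\ge2$ is sharp.

## 2. Notation and standard tools

For a compact set $L$ and a linear functional $\lambda$, put
$$\|f\|_L=\max_L|f|,\qquad \|\lambda\|_L^*=\sup\{|\lambda(f)|:\|f\|_L\le1\}\in[0,\infty].$$
We abbreviate plurisubharmonic to psh. We use without comment that $L^2$ bounds for holomorphic functions give uniform bounds on interior compact sets.

**(H) Hörmander's estimate** ([H, §4.4], [De, Ch. VIII]). Let $M$ be a bounded pseudoconvex domain in $\mathbb C^2$, or an open Riemann surface with a fixed Hermitian metric. Let $\beta$ be a bounded smooth $\bar\partial$-closed $(0,1)$-form. On a surface, assume that its support lies in a fixed compact set. Let $U$ be a bounded continuous psh function with $U\ge t$ on $\operatorname{supp}\beta$. Then for every real $m\ge0$ there is a smooth $v_m$ with $\bar\partial v_m=\beta$ and
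$$\int_N|v_m|^2e^{-2mU}\le C_Ne^{-2mt}\sup|\beta|^2\qquad\text{for all compact }N\subset M.$$
Here $C_N$ is independent of $m$ and $\beta$. For $m=0$ the solution can be chosen linear in $\beta$.

**(T) Thin sets** ([AG, Ch. 7], [R, §5.4]). A plane set that is thin at $a$ misses arbitrarily small circles centred at $a$. A finite union of sets thin at $a$ is thin at $a$. If $u$ is subharmonic and $u(a)>c$, then $\{u\le c\}$ is thin at $a$.

**(E) Evans' theorem** ([R, §5.5]). A nonempty compact polar set in $\mathbb C$ carries a probability measure whose logarithmic potential is $-\infty$ on that set.

## 3. Proof of Theorem A

The implications (4)⇒(1)⇒(2) are clear.

### (2) implies (3)

By the Dynin–Mityagin basis theorem and the Grothendieck–Pietsch criterion [MV, §28], a nuclear Fréchet space with a basis is a Köthe space whose weights $a_{n,k}$ have the following property: for each $k$ there is $l$ with $\sum_na_{n,k}/a_{n,l}<\infty$.

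Project the basis onto $\mathcal O(R)$, restrict the coordinate functionals, and discard zero terms. This gives nonzero $e_n\in\mathcal O(R)$ and $\lambda_n\in\mathcal O(R)'$ with $f=\sum\lambda_n(f)e_n$ for all $f$. Moreover, for every core $L$ there is a core $L'\Supset L$ with
$$\sum_n\|e_n\|_L\,\|\lambda_n\|_{L'}^*<\infty.\tag{3.1}$$
The use of this summability to exclude bases goes back to [MZ].

Fix a core $L_0$ and a core $Q\Supset L_0'$. Suppose that an end $V$ of $Q$ is neither parabolic nor regular. We shall find a compact set $S$ and a point $z$ outside its holomorphic hull such that $|f(z)|\le C\|f\|_S$ for all $f$, which is impossible.

We use the following comparison. If $N\Supset Q$ and $A,B\subset N$ are cores, and $\alpha,\beta\ge0$, then
$$\alpha h_A+\beta h_B\le1\text{ on }V\cap\partial N\quad\Longrightarrow\quad \alpha h_A+\beta h_B\le h_N\text{ on }V\setminus N.\tag{3.2}$$
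To see this, apply the maximum principle to $\alpha h_{A,N_1}+\beta h_{B,N_1}-h_{N,N_1}$ on $(V\cap\operatorname{int}N_1)\setminus N$, and let $N_1\uparrow R$.

**Step 1: using that $V$ is not parabolic.** Put $u=1-h_Q$ on $V$ and $u=0$ elsewhere. This function is continuous and subharmonic, and $0<u<1$ on $V$. Fix a core $Q^+\Supset Q$ and let $\eta=\min_{V\cap\partial Q^+}u\in(0,1)$. Applying (3.2) to $h_Q/(1-\eta)$ gives
$$u\ge\eta\quad\text{on }V\setminus Q^+.\tag{3.3}$$

**Step 2: using that $V$ is not regular.** We claim that for some core $P\supset Q^+$ the set
$$Z=\{z\in V:h_P(z)+\tfrac\eta2h_{L_0}(z)>1\}$$
is not relatively compact in $R$.

Otherwise (3.2) gives cores $Q^+=P_0\Subset P_1\Subset\cdots$ with
$$h_{P_k}+\tfrac\eta2h_{L_0}\le h_{P_{k+1}}\quad\text{on }V\setminus P_{k+1}.$$
Summing, we get $\frac{k\eta}2h_{L_0}\le1$ on $V\setminus P_k$. The maximum principle gives $h_Q\le h_{L_0}/\min_Qh_{L_0}$, so $V$ would be regular. This proves the claim.

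Now choose, in this order:

* a core $L_1\Supset P$ with $h_{L_0,L_1}\ge\frac12h_{L_0}$ on $P$;
* a point $z\in Z\setminus L_1'$;
* a core $L_2\Supset L_1'$, containing $z$ in its interior, so large that
$$\varepsilon:=1-h_{P,L_2}(z)<\eta\delta,\qquad\text{where }\delta:=\tfrac12h_{L_0,L_2}(z).$$

The last choice is possible because $z\in Z$.

**Step 3: an inequality for functions.** Let $0\neq e\in\mathcal O(R)$ and $a_i=\log\|e\|_{L_i}$, so that $a_0\le a_1\le a_2$. The two-constants theorem in $L_1$ gives
$$\log|e|\le a_1-(a_1-a_0)h_{L_0,L_1}\le a_1-\tfrac12(a_1-a_0)h_{L_0,L_2}\quad\text{on }P.$$
The maximum principle on $L_2\setminus P$ then gives
$$\log|e|\le a_1-\tfrac12(a_1-a_0)h_{L_0,L_2}+(a_2-a_1)(1-h_{P,L_2})$$
there. At $z$ the right side is $a_1-\delta(a_1-a_0)+\varepsilon(a_2-a_1)$. Since $\delta\ge\delta(1-\eta)$ and $\varepsilon<\delta\eta$, we obtain
$$|e(z)|\le\|e\|_{L_0}^{\delta(1-\eta)}\,\|e\|_{L_1}^{1-\delta}\,\|e\|_{L_2}^{\delta\eta}.\tag{3.4}$$

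**Step 4: an inequality for functionals.** This step localizes to $V$ the $\bar\partial$ argument of [A1, A2]. Choose a core $N\Supset L_2'$ and put $S=L_1'\cup(N\setminus V)$. Take a smooth $\chi:R\to[0,1]$ that equals $1$ near $(R\setminus V)\cup Q^+$ and vanishes on $V\setminus L_1'$. By (3.3), $u\ge\eta$ on the compact set $\operatorname{supp}d\chi\subset L_1'$.

Let $\|f\|_S\le1$. Then $|\chi f|\le1$ on $N$. Solve $\bar\partial v_m=f\bar\partial\chi$ by (H), with $U=u$ and $t=\eta$. The function $f_m=\chi f-v_m$ is holomorphic. Since $u=0$ and $\chi=1$ on $Q$, and $u\le1$ everywhere,
$$\|f-f_m\|_{L_0'}\le Ce^{-m\eta},\qquad\|f_m\|_{L_2'}\le Ce^{m(1-\eta)}.$$
Write $b_i=\|\lambda_n\|^*_{L_i'}$, so that $0<b_2\le b_0<\infty$. We have shown that
$$\|\lambda_n\|_S^*\le C\big(e^{-m\eta}b_0+e^{m(1-\eta)}b_2\big)\qquad(m\ge0).$$
Taking $e^m=b_0/b_2$ gives $\|\lambda_n\|_S^*\le2Cb_0^{1-\eta}b_2^\eta$. Also $\|\lambda_n\|_S^*\le b_1$, because $S\supset L_1'$. A weighted geometric mean of these two bounds is
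$$\|\lambda_n\|_S^*\le C'\,b_0^{\delta(1-\eta)}\,b_1^{1-\delta}\,b_2^{\delta\eta},\tag{3.5}$$
with $C'$ independent of $n$.

**Step 5: the contradiction.** The exponents in (3.4) and (3.5) agree and sum to $1$. Hölder's inequality and (3.1) therefore give $\sum_n|e_n(z)|\,\|\lambda_n\|_S^*<\infty$. Hence $|f(z)|\le C''\|f\|_S$ for every $f\in\mathcal O(R)$. Applying this to powers of $f$ shows that $z$ lies in the holomorphic hull of $S$.

By the Runge–Behnke–Stein theorem, that hull is the union of $S$ and the relatively compact components of $R\setminus S$. But the end of $L_1'$ containing $z$ lies in $V$, so it misses $S$, and it is not relatively compact. This contradiction proves (3).

### (3) implies (4)

Let $Q$ be a core as in (3). If all its ends are regular, then $-h_Q$ is a bounded subharmonic exhaustion, so $\mathcal O(R)\cong\mathcal O(\Delta)$. If all are parabolic, then $h_Q\equiv1$. Every subharmonic function bounded above then attains its supremum on $Q$ and is constant, so $\mathcal O(R)\cong\mathcal O(\mathbb C)$.

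Otherwise, let $V_1$ be the union of the regular ends and $V_2$ the union of the parabolic ends. Form $R_i$ from $Q\cup V_i$ by sewing discs onto the remaining boundary circles. Let $Q_i\subset R_i$ be the union of $Q$ and these discs. By the two cases just treated,
$$F:=\mathcal O(R_1)\times\mathcal O(R_2)\cong\mathcal O(\Delta)\times\mathcal O(\mathbb C).$$

Choose smooth functions with $\chi_1+\chi_2=1$ on $R$ and $\chi_i=1$ near $\overline{V_i}$. Multiplication by $\chi_i$, followed by extension by zero, carries functions on $R$ to functions on $R_i$, and conversely. Let $G$ and $G_i$ be the linear solution operators from (H) on $R$ and $R_i$, for forms supported in $Q$. Define continuous operators $J:\mathcal O(R)\to F$ and $J':F\to\mathcal O(R)$ by
$$Jf=\big(\chi_if-G_i(f\bar\partial\chi_i)\big)_{i=1,2},\qquad J'(f_1,f_2)=\sum_{i=1}^2\big(\chi_if_i-G(f_i\bar\partial\chi_i)\big).$$

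The functions $\chi_1^2+\chi_2^2-1$ and $\chi_1\chi_2$ are supported in $Q$. On $R_i$, the function $\chi_i^2-1$ is supported in $Q_i$. Hence every continuous seminorm of $(J'J-I)f$ is bounded by a multiple of $\|f\|_Q$. Likewise, every continuous seminorm of $(JJ'-I)(f_1,f_2)$ is bounded by a multiple of $\|f_1\|_{Q_1}+\|f_2\|_{Q_2}$.

By Montel's theorem, $J'J-I$ and $JJ'-I$ are compact. By the Riesz theory of compact operators on Fréchet spaces, $J$ has finite-dimensional kernel and closed range of finite codimension. Closed subspaces of equal finite codimension are isomorphic, and $F\cong F\times\mathbb C$. Therefore $\mathcal O(R)\cong F$. ∎

## 4. Proof of Theorem B

After a Möbius transformation we may assume that $z_0=\infty\in D$. Then $K=\widehat{\mathbb C}\setminus D$ is a nonempty compact subset of $\mathbb C$. Let $Y=D\times\mathbb C$, a Stein manifold, and let $\widehat E$ denote the $\mathcal O(Y)$-hull of a compact set $E$.

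**Proposition 4.1.** *There is an open neighbourhood $W$ of $D\times K$ in $Y$ such that, for every compact $E\subset W$, the hull $\widehat E$ misses the diagonal $\{z=w\}$.*

*Deduction of Theorem B.* Exhaust $W$ by compact sets $E_n$. The function $1/(z-w)$ is holomorphic near $\widehat{E_n}$. By the Oka–Weil theorem and Taylor expansion in $w$, there are polynomials $k_n(z,w)$ in $w$, with coefficients in $\mathcal O(D)$, such that $|k_n-1/(z-w)|<1/n$ on $E_n$. Put
$$T_nf(z)=f(\infty)+\frac1{2\pi i}\int_\gamma f(w)k_n(z,w)\,dw,$$
where $\gamma$ is any cycle in $\mathbb C\setminus K$ winding once around each point of $K$. The integral does not depend on $\gamma$. Taking a large circle shows that $T_n$ involves only finitely many Taylor coefficients of $f$ at $\infty$, so it has the required form.

Given a compact $L\subset D$, choose $\gamma$ so close to $K$ that $L\times\gamma\subset W$ and $\gamma$ does not wind around any point of $L$. Cauchy's formula gives $\|T_nf-f\|_L\le C\|f\|_\gamma/n$ for large $n$. ∎

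We need a standard form of Rossi's local maximum principle.

**(L)** *Let $X=\widehat E$, let $N\subset X$ be compact, and let $\Phi$ be psh near $N$. If $\Phi<0$ on $N\cap(E\cup\overline{X\setminus N})$, then $\Phi<0$ on $N$.*

Indeed, choose $c<0$ with $\Phi<c$ on that compact set. The function $\max(\Phi,c)$ near $N$ and the constant $c$ near $\overline{X\setminus N}$ patch to a psh function near $X$, equal to $c$ on $E$. In a small Stein Runge neighbourhood of $X$, the psh hull of $E$ is $X$ [H, §§4.3, 5.2]. So $\Phi\le c$ on $N$.

A *cell* is a pair $(B,S)$, where $B$ is an open disc centred at a point of $K$, with $\partial B\subset D$, and $S\subset B$ is compact. A set $X\subset Y$ *fits* the cell if
$$X\cap(\overline B\times\overline B)\subset\overline B\times S.$$

**Lemma 4.2.** *To each cell $(B,S)$ one can assign*

* *an open set $W_{B,S}\subset Y$ containing $D\times K$ and $(D\setminus\overline B)\times\mathbb C$, and*
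* *a family of cells $(B_i,S_i)$, its children, with radii at most half that of $B$ and with only finitely many radii exceeding any given positive number,*

*with the following property. If $E\subset W_{B,S}$ is compact and $\widehat E$ fits $(B,S)$, then $\widehat E$ fits every child, and every $z\in B$ with $(z,z)\in\widehat E$ lies in some $B_i$.*

*Proof.* We shall construct a subharmonic function $v$ on $B$, a function $H$ harmonic near $\overline B\setminus K$, and children with $\overline{B_i}\subset B$, such that:

* (a) $v(w)<H(z)$ on $\partial B\times S$ and on $(\overline B\setminus K)\times(K\cap B)$;
* (b) $v>H$ on $B\setminus(K\cup\bigcup_iB_i)$;
* (c) $v>\sup_{\overline{B_i}\setminus K}H$ on $\overline{B_i}\setminus S_i$, for each $i$.

Given these, put
$$W_{B,S}=\big(Y\setminus(\overline B\times\overline B)\big)\cup\{(z,w)\in(\overline B\setminus K)\times B:v(w)<H(z)\}.$$
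This set is open, and it contains $D\times K$ by (a). Apply (L) to $\Phi=v(w)-H(z)$ and $N=\widehat E\cap(\overline B\times\overline B)$. Since $\widehat E$ fits the cell, the relative boundary of $N$ in $\widehat E$ lies in $\partial B\times S$. So $\Phi<0$ on $N$, and (c) and (b) give the two conclusions.

*Case 1: $K\cap B$ is polar.* By (E), there is a negative subharmonic Green potential $v$ on $B$ that is $-\infty$ on $K\cap B$, harmonic elsewhere, and zero on $\partial B$. Put $H=v-c$, where $c>0$ and $v<-c$ on $S$. It extends harmonically across $\partial B$ by reflection. Then (a) and (b) hold, with no children.

*Case 2: $K\cap B$ is not polar.* Let $1-h$ be the capacitary potential of $K\cap B$ in $B$. We use the following standard facts [AG, Chs. 5, 7]. The function $h$ is subharmonic on $B$, with $0\le h<1$. It is positive and harmonic on the connected set $B\setminus K$, with boundary value $1$ on $\partial B$. The set
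$$I=\{a\in K\cap B:h(a)>0\}$$
is polar, and $K$ is thin at each point of $I$.

Choose $\theta\in(0,1)$ with $h<\theta$ on $S$, and choose $\sigma\in(\theta,1)$. Put $H=\theta h$, extended across $\partial B$ by reflection. By (T) and upper semicontinuity, each $a\in I$ is the centre of arbitrarily small discs $B_a$ with closure in $B$ such that
$$\partial B_a\subset D,\qquad\sigma\min_{\partial B_a}h>\theta\sup_{\overline{B_a}}h.\tag{4.1}$$

The sets $I_j=\{a\in K\cap B:h(a)\ge1/j\}$ are compact. Inductively, cover $I_j\setminus\bigcup_{l<j}U_l$ by finitely many discs satisfying (4.1), of radius at most $2^{-j}$ times that of $B$, and call their union $U_j$. Since $\partial U_l\subset D$, we can make $\overline{U_j}$ disjoint from all earlier $\overline{U_l}$. The discs so chosen, for all $j$, are the $B_i$. They cover $I$.

Apply (E) to each nonempty $I_j$ and sum the measures with weights $2^{-j}$. The resulting Green potential is a subharmonic function $p\le0$ on $B$ that is harmonic off $K$ and equals $-\infty$ on $I$. Choose $\varepsilon_j\in(0,1)$ so that $h+\varepsilon_jp>0$ on the boundary circles of all the discs forming $U_j$. Define
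$$v_j=\begin{cases}h+\varepsilon_jp&\text{on }U_j,\\ \max(h+\varepsilon_jp,0)&\text{on }B\setminus U_j,\end{cases}\qquad v=\sigma h+(1-\sigma)\sum_{j\ge1}2^{-j}v_j.$$
The two formulas for $v_j$ agree near $\partial U_j$, so $v_j$ is subharmonic. Also $h+p\le v_j\le h$. Hence $v$ is subharmonic, $v\le h$, and $v=-\infty$ on $I$.

It follows that $v<\theta$ on $S$ and $v\le0$ on $K\cap B$, which gives (a). Off $\bigcup U_j$ we have $v\ge\sigma h$, which gives (b).

Finally, let $B_i$ be one of the discs forming $U_j$. On $\overline{B_i}$ we have $v_l\ge0$ for all $l\ne j$, and $v_j>0$ near $\partial B_i$. So $v\ge\sigma h$ at the points of $\overline{B_i}$ near $\partial B_i$. By (4.1) and the continuity of $h$ there, (c) holds for a suitable compact $S_i\subset B_i$. ∎

*Proof of Proposition 4.1.* Take a cell $(B_0,S_0)$ in which $S_0$ is a closed disc containing $K$ in its interior. Apply the lemma to it, to its children, and so on. Put
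$$W=(D\times\operatorname{int}S_0)\cap\bigcap W_{B,S},$$
where the intersection runs over all these cells. Their centres lie in $K$, and only finitely many have radius exceeding a given positive number. So their closed discs form a locally finite family in $D$, and $W$ is an open neighbourhood of $D\times K$.

If $E\subset W$ is compact, then $\widehat E\subset D\times S_0$. Thus $\widehat E$ fits $(B_0,S_0)$, and by induction it fits every cell. If $(z,z)\in\widehat E$, then $z$ lies in a disc of every generation. This forces $z\in K$, contrary to $z\in D$. ∎

## 5. Proof of Theorem C

The BAP passes to complemented subspaces, and $\mathcal O(\Omega)$ is complemented in $\mathcal O(\Omega\times\Delta^{d-2})$. So it suffices to treat $d=2$.

Call a continuous subharmonic function $\psi:\Delta\to[-\infty,\infty)$ *admissible* if $\big|\psi(\zeta)-\log|\zeta|\big|\le c_0$ for some $c_0>0$ and all $\zeta\ne0$, and there is a point $b\in\Delta\setminus\{0\}$ such that:

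* (α) $b$ lies on the boundary of an open disc on which $\psi<0$;
* (β) for some closed disc $B\subset\Delta\setminus\{0\}$ centred at $b$, we have $\psi(\zeta)>0$ whenever $\zeta\in B\setminus\{b\}$ and $|\zeta|\le|b|$.

For example, $\psi(\zeta)=\log|4\zeta/3|-2\operatorname{Re}\zeta+3/2$ is admissible, with $b=3/4$.

**Proposition 5.1.** *Let $\psi$ be admissible and let $T$ be sufficiently large. Let $\varphi$ be subharmonic on $\Delta$, with $\varphi(0)=T$ and $\varphi=-\infty$ on a dense set. Then*
$$\Omega=\{(x,\zeta)\in\Delta^2:\varphi(x)+\psi(\zeta)<0\}$$
*is a pseudoconvex Runge domain, and $\mathcal O(\Omega)$ fails the BAP.*

One may take $\varphi(x)=T+\sum\gamma_j\log|1-x/\xi_j|$, where $\{\xi_j\}$ is dense in $\Delta\setminus\{0\}$, $\gamma_j>0$, and $\sum\gamma_j\log(2/|\xi_j|)<\infty$.

*Proof.* As a sublevel set of a psh function on the bidisc, $\Omega$ is pseudoconvex and Runge [H, §4.3]. It contains $\Delta\times\{0\}$, and it contains $\{x\}\times\Delta$ for a dense set of $x$. Hence it is connected.

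**Step 1: choices in the $\zeta$-disc.** By (β), choose $c>0$ with $\psi>2c$ on $\partial B\cap\{|\zeta|\le|b|\}$. Put $M_1=c_0$ and $t_1=c$, and choose $\kappa_1\in(0,1)$ with $\kappa_1M_1<t_1$.

Conditions (α) and (β) imply $\psi(b)=0$. Shrink the disc in (α), keeping $b$ on its boundary, so that the concentric disc of twice the radius is relatively compact in $\Delta$. Let $J_1$ be a slightly smaller closed concentric disc. Let $z\in\operatorname{int}B$ be a point of the open segment $(0,b)$, close to $b$.

By continuity and Hadamard's three-circles theorem, we can choose $J_1$ and $z$ so that $\psi(z)<c$ and, for $i=1$ and all $s<1$ close to $1$,
$$|f(z)|\le\|f\|_{J_i}^{1-\kappa_i}\,\|f\|_{s\overline\Delta}^{\kappa_i}\qquad(f\in\mathcal O(\Delta)).\tag{5.1}$$
Fix $|z|<\rho<\rho'<|b|$, and fix such an $s$ with $s\rho>|z|$.

The compact set $W=B\cap\{|\zeta|\le\rho'\}$ contains $z$. By (β), $\psi>\varepsilon$ on $W$ for some $\varepsilon\in(0,c)$. The boundary of $W$ is covered by the open sets $\{|\zeta|>\rho\}$ and $\{\psi>2c\}$. So there is $\chi\in C_c^\infty(\{\psi>\varepsilon\})$, equal to $1$ near $W$, with
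$$\bar\partial\chi=\beta_0+\beta_1,\qquad\operatorname{supp}\beta_0\subset\{|\zeta|>\rho\},\qquad\operatorname{supp}\beta_1\subset\{\psi>2c\}.$$
Here the smooth forms $\beta_i$ come from a partition of unity and are supported in $\operatorname{supp}d\chi$.

Now put
$$J_0=\{|\zeta|\le e^{-T-c_0-1}\},\qquad M_0=T-c_0-1,\qquad t_0=M_0+\log\rho.$$
For large $T$, the three-circles theorem gives (5.1) for $i=0$, with
$$1-\kappa_0=\frac{\log(s/|z|)}{\log s+T+c_0+1}\in(0,1).$$
As $T\to\infty$, we have $\kappa_0M_0-t_0\to\log(|z|/(s\rho))<0$. Fix $T$ so large that $M_0+\log|z|>0$ and
$$\kappa_iM_i<t_i\qquad(i=0,1).\tag{5.2}$$

**Step 2: three compact sets.** Suppose that continuous finite-rank operators $T_n$ converge pointwise to the identity on $\mathcal O(\Omega)$. By the Banach–Steinhaus theorem, for each compact $L\subset\Omega$ there is a compact $L'\subset\Omega$ with
$$\|T_nF\|_L\le C_L\|F\|_{L'}\qquad\text{for all }n\text{ and }F.\tag{5.3}$$
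For each set $L_i$ below, let $N_i$ be a compact neighbourhood of $L_i'$ in $\Omega$.

Since $\{0\}\times J_0\subset\Omega$, there is a closed disc $X_0$ centred at $0$ with $L_0:=X_0\times J_0\subset\Omega$. Points of $N_0$ with $x=0$ satisfy $\psi<-T$. By compactness, so do the points of $N_0$ with $x$ near $0$. By (T), we can therefore choose an open disc $D_0\subset X_0$ centred at $0$ such that
$$\varphi>T-1\text{ on }\partial D_0,\qquad\psi<-T\text{ on }N_0\cap\{x\in D_0\}.\tag{5.4}$$

There is $x_1\in D_0$ with $\varphi(x_1)=0$. Indeed, follow a segment from a point of $D_0$ where $\varphi=-\infty$ to the origin. Let $x_1$ be its first point in the closed set $\{\varphi\ge0\}$. If $\varphi(x_1)>0$, then by (T) we have $\varphi>0$ on arbitrarily small circles about $x_1$. These cross the earlier part of the segment, which is impossible.

Since $\{x_1\}\times J_1\subset\Omega$, there is a closed disc $X_1\subset D_0$ centred at $x_1$ with $L_1:=X_1\times J_1\subset\Omega$. As before, choose an open disc $D_1\subset X_1$ centred at $x_1$ such that
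$$\varphi>-\varepsilon\text{ on }\partial D_1,\qquad\psi<0\text{ on }N_1\cap\{x\in D_1\}.\tag{5.5}$$

Finally, choose $x_2\in D_1$ with $\varphi(x_2)=-\infty$. Put $p=(x_2,z)$ and $L_2=\{x_2\}\times s\overline\Delta$. Applying (5.1) on the disc $\{x_2\}\times\Delta\subset\Omega$ gives
$$|F(p)|\le\|F\|_{L_i}^{1-\kappa_i}\|F\|_{L_2}^{\kappa_i}\qquad(F\in\mathcal O(\Omega),\ i=0,1).\tag{5.6}$$

**Step 3: two weights.** On $\Omega$ define
$$U_0=\mathbf 1_{D_0}(x)\,(\log|\zeta|+M_0)^+,\qquad U_1=\mathbf 1_{D_1}(x)\,(\psi(\zeta)-\varepsilon)^+,$$
$$\tilde\chi=\mathbf 1_{D_1}(x)\,\chi(\zeta),\qquad\tilde\beta_i=\mathbf 1_{D_1}(x)\,\beta_i(\zeta).$$
By (5.4), points of $\Omega$ over $\partial D_0$ satisfy $\log|\zeta|<-M_0$. By (5.5), points of $\Omega$ over $\partial D_1$ satisfy $\psi<\varepsilon$. So each of these expressions vanishes near every point of $\Omega$ at which its indicator function jumps.

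Consequently the $U_i$ are continuous and psh, and $\tilde\chi$ is smooth. The $\tilde\beta_i$ are bounded smooth $\bar\partial$-closed forms with $\bar\partial\tilde\chi=\tilde\beta_0+\tilde\beta_1$. By Step 1, (5.4) and (5.5):

* $0\le U_i\le M_i$, and $U_i\ge t_i$ on $\operatorname{supp}\tilde\beta_i$;
* $U_0=U_1=\tilde\chi=0$ on $N_0$, and $U_1=0$ on $N_1$;
* $U_i(p)<t_i$, and near $p$ we have $\tilde\chi=1$ and $\tilde\beta_i=0$.

For $m\in\mathbb N$, solve $\bar\partial v_{i,m}=\tilde\beta_i$ by (H), with $U=U_i$ and $t=t_i$. Define holomorphic functions
$$F_m=\tilde\chi-v_{0,m}-v_{1,m},\qquad g_{i,m}=v_{i,m+1}-v_{i,m}.$$
By the listed properties, $v_{i,m}\to0$ in $L^2(N_0)$ and in $L^2$ near $p$. Hence
$$\|F_m\|_{L_0'}\to0,\qquad F_m(p)\to1.\tag{5.7}$$
Since $U_i=0$ on $N_i$ and $U_i\le M_i$ on $N_2$, we also have
$$\|g_{i,m}\|_{L_i'}\le Ce^{-mt_i},\qquad\|g_{i,m}\|_{L_2'}\le Ce^{m(M_i-t_i)}.\tag{5.8}$$

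**Step 4: the contradiction.** Combining (5.3), (5.6) and (5.8) gives
$$|T_ng_{i,m}(p)|\le Ce^{m(\kappa_iM_i-t_i)},$$
with $C$ independent of $n$ and $m$. We have $F_m-F_{m+1}=g_{0,m}+g_{1,m}$. So by (5.2) there is $q\in(0,1)$ with
$$|T_nF_m(p)-T_nF_{m+1}(p)|\le 2Cq^m\qquad\text{for all }n,m.\tag{5.9}$$

We now use finite rank together with a continuous norm, as in the examples of Dubinsky and Vogt. Fix $n$. By (5.3) and (5.7), $\|T_nF_m\|_{L_0}\to0$ as $m\to\infty$. Since $L_0$ has interior and $\Omega$ is connected, $\|\cdot\|_{L_0}$ is a norm on the finite-dimensional range of $T_n$. Hence $T_nF_m(p)\to0$ as $m\to\infty$.

Summing (5.9) from $m$ to infinity now gives $|T_nF_m(p)|\le 2Cq^m/(1-q)$. Letting $n\to\infty$ gives the same bound for $|F_m(p)|$. This contradicts (5.7). ∎

**Making $\Omega$ contractible.** Let $A$ be a smoothly bounded Jordan domain with $0\in A$ and $\overline A\subset\Delta$, such that $|\zeta|$ restricted to $\overline A$ has a strict local minimum at some $b\in\partial A$. For example, take a thin hook that starts at the origin and whose rounded tip points back towards the origin.

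Let $\Phi:A\to\Delta$ be conformal with $\Phi(0)=0$. Let $\Psi$ map $\Delta\setminus\overline A$ conformally onto an annulus $\{1<|w|<r\}$, with $\partial A$ corresponding to the unit circle. Both maps extend smoothly to $\partial A$, with nonvanishing derivatives. Put
$$\psi=\log|\Phi|\ \text{ on }\overline A,\qquad\psi=k\log|\Psi|\ \text{ on }\Delta\setminus\overline A.$$
Away from $0$, the distributional Laplacian of $\psi$ is $k|\Psi'|-|\Phi'|$ times arc length on $\partial A$. So $\psi$ is subharmonic for large $k$. It is negative on $A$ and positive off $\overline A$, and $\psi-\log|\zeta|$ is bounded. Hence $\psi$ is admissible.

Retract $\Delta$ onto $\overline A$ along the $\Psi$-preimages of radii. Then contract $\overline A$ to $0$ along the $\Phi$-preimages of radii. The function $\psi$ does not increase during this deformation. Applied in the variable $\zeta$, it is therefore a deformation retraction of $\Omega$ onto $\Delta\times\{0\}$. So $\Omega$ is contractible, and Theorem C follows from Proposition 5.1. ∎

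## References

[AG] D. H. Armitage, S. J. Gardiner, *Classical Potential Theory*, Springer, 2001.

[A1] A. Aytuna, On Stein manifolds $M$ for which $\mathcal O(M)$ is isomorphic to $\mathcal O(\Delta^n)$ as Fréchet spaces, *Manuscripta Math.* 62 (1988), 297–315.

[A2] A. Aytuna, Stein manifolds $M$ for which $\mathcal O(M)$ has the property $\widetilde\Omega$, arXiv:1312.2760.

[A3] A. Aytuna, Tameness in Fréchet spaces of analytic functions, *Studia Math.* 232 (2016); arXiv:1603.01835.

[AKT] A. Aytuna, J. Krone, T. Terzioğlu, Complemented infinite type power series subspaces of nuclear Fréchet spaces, *Math. Ann.* 283 (1989), 193–202.

[AS] A. Aytuna, A. Sadullaev, Parabolic Stein manifolds, *Math. Scand.* 114 (2014), 86–109.

[B1] J. Bonet, Seminar about the bounded approximation property in Fréchet spaces, arXiv:2004.10514.

[B2] J. Bonet, Every separable complex Fréchet space with a continuous norm is isomorphic to a space of holomorphic functions, arXiv:2002.12677.

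[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.

[DV] P. Domański, D. Vogt, The space of real-analytic functions has no basis, *Studia Math.* 142 (2000), 187–200.

[Du] E. Dubinsky, Nuclear Fréchet spaces without the bounded approximation property, *Studia Math.* 71 (1981), 85–105.

[H] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.

[MV] R. Meise, D. Vogt, *Introduction to Functional Analysis*, Oxford University Press, 1997.

[MH] B. S. Mityagin, G. M. Henkin, Linear problems of complex analysis, *Russian Math. Surveys* 26:4 (1971), 99–164.

[MZ] B. S. Mityagin, N. M. Zobin, Contre-exemple à l'existence d'une base dans un espace de Fréchet nucléaire, *C. R. Acad. Sci. Paris Sér. A* 279 (1974).

[R] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[V] D. Vogt, A nuclear Fréchet space consisting of $C^\infty$-functions and failing the bounded approximation property, *Proc. Amer. Math. Soc.* 138 (2010), 1421–1423.

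[Z] V. P. Zakharyuta, Spaces of functions of one variable, analytic in open sets and on compacta, *Math. USSR-Sb.* 11 (1970), 75–88.

[ZSS] V. P. Zakharyuta, O. S. Semiguk, N. I. Skiba, Spaces of analytic functions (isomorphisms, bases), in *99 unsolved problems in linear and complex analysis*, Zap. Nauchn. Sem. LOMI 81 (1978), 25–28.
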